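\documentclass[12pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\p}{\partial}
\newcommand{\D}{\Delta}
\renewcommand{\phi}{\varphi}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PX}{\mathbb{P}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\spde}{\textsc{spde}}
\newcommand{\kjma}{\textsc{kjma}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Nucleation and growth for slow-fast stochastic partial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Averaging replaces a slow-fast system by a deterministic equation with
a Gaussian correction. On a large domain both approximations eventually
fail, because one rare fluctuation can move the whole system to another
state. This article identifies the macroscopic model that takes over.
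We treat fully coupled cooperative reaction-diffusion systems
on~$\R^d$ whose averaged equation is bistable. On a space-time scale
exponentially large in~$1/\e$, the slow component converges to the
Kolmogorov--Johnson--Mehl--Avrami field: nuclei appear at Poisson
points and grow at the front speed of the averaged equation. Avrami's
law follows. The proof needs neither reversibility nor any assumption
on the optimal transition path. For the stochastic FitzHugh--Nagumo
system a variational formula gives the exponent of the scale.
\end{abstract}

\noindent\textit{Keywords:} slow-fast systems, averaging,
metastability, nucleation, Avrami law

\section{Introduction}\label{sec:intro}

Many spatially extended systems couple a slowly evolving field to a
rapidly fluctuating one, and model reduction seeks a closed description
of the slow field. For stochastic partial differential equations
(\spde{}s) the first such description is the averaged
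equation~\cite{CF}. Wang and Roberts~\cite{WR} allowed slow
nonlinearities that are not Lipschitz and added a Gaussian correction,
the deviation; see~\cite{RXY} for later developments. These results
hold on a bounded domain for a bounded time. Yet the FitzHugh--Nagumo
example of~\cite{WR} becomes bistable once the domain is long enough.
Its long-time behaviour is then decided by transitions between stable
states, which neither approximation can see.

On a bounded domain such transitions are studied by large
deviations~\cite{FJL,Kifer,BGTV,WRD}, and for gradient \spde{}s by the
Eyring--Kramers formula~\cite{Barret,BG,BD}. On a very large domain the
mechanism changes. Droplets of the favoured state appear at many
places, then grow and merge. The classical model of this process, due
to Kolmogorov, Johnson, Mehl and Avrami (\kjma)~\cite{Kol,JM,Avr},
postulates Poisson nucleation and growth at constant speed. For kinetic
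Ising models, rigorous results give the logarithm of the relaxation time
in infinite volume~\cite{DS,SS,CM} and the sharp time of the first
nucleation in a large box~\cite{BHS}. The closest work on \spde{}s is
by Vanden-Eijnden and Westdickenberg~\cite{VW}. They cut a
one-dimensional equation into nearly independent subsystems and reached
the \kjma\ model by a formal argument. We know of no proof of the
\kjma\ limit for any \spde, reversible or not.

This article proves that limit for the slow-fast system
\begin{align}
du^\e&=\big[\D u^\e+f(u^\e,v^\e)\big]\,dt\,,\label{e:u}\\
dv^\e&=\frac1\e\big[\D v^\e+g(u^\e,v^\e)\big]\,dt
 +\frac1{\sqrt\e}\,\rho*dW(t)\,,\label{e:v}
\end{align}
on~$\R^d$, in every dimension. Suppose that the averaged equation has
two stable constant states $a<b$, and that $b$ invades~$a$ at speed
$c>0$. Started below~$a$, the averaged solution tends to~$a$ and stays
there. We show that there is an exponentially large scale~$T_\e$ on
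which the true solution instead converges to the \kjma\ field. In
particular
\begin{equation}\label{e:avrami}
\lim_{\e\to0}\EX\, u^\e(T_\e t,0)
=b-(b-a)\exp\Big(-\frac{\omega_d\,c^d\,t^{d+1}}{d+1}\Big)\,,\qquad t>0\,,
\end{equation}
where $\omega_d$ is the volume of the unit ball. This is Avrami's law.

The main obstacle is that a droplet of nearly critical size might
survive for very long and so give the metastable phase a long memory.
We exclude this without classifying critical droplets.
Section~\ref{sec:average} shows that every solution of the averaged
equation that neither decays nor invades is exponentially unstable.
Section~\ref{sec:memory} bounds the response of~$u^\e$ to a positive
shift of the noise, by an analogue of Russo's formula, and the two
facts together rule out long-lived droplets. The use of the spatial
gradient to detect instability is classical for steady states, and our
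instability lemma is related to the sharp threshold theorems
of~\cite{DM,Pol}. The comparison with a deterministic equation on
space-time blocks is in the tradition of~\cite{DN}.
Section~\ref{sec:nucleation} proves the limit theorem, and
Section~\ref{sec:fhn} treats the FitzHugh--Nagumo system.

\section{Preliminaries and main results}\label{sec:pre}

Let $W$ be a cylindrical Wiener process on~$L^2(\R^d)$, defined for all
$t\in\R$. Write $B(x,r)$ for a closed ball and
$\langle x\rangle=(1+|x|^2)^{1/2}$. We use four hypotheses. The first
two concern the system.
\begin{description}
\item[H$_1$] $f,g\in C^2(\R^2)$, and for some constants $\kappa,C_0>0$
\[
f_u\le C_0\,,\quad \kappa\le f_v\le C_0\,,\quad
0\le g_u\le C_0\,,\quad -C_0\le g_v\le-\kappa\,.
\]
The derivative~$f_u$ and all second derivatives of $f$ and~$g$ are
bounded by a polynomial in~$|u|$, and $f(u,0)/u\to-\infty$ as
$|u|\to\infty$.
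\item[H$_2$] $\rho\in C_c^\infty(\R^d)$ is radial, nonnegative and not
identically zero.
\end{description}
For a bounded continuous function~$\phi$ on~$\R^d$,
equation~\eqref{e:v} with $u^\e$ frozen at~$\phi$ has a unique
stationary solution~$\eta_\phi$. Its law at a fixed time does not
depend on~$\e$. The averaged equation is
\begin{equation}\label{e:av}
\p_tw=\D w+\bar F(w)\,,\qquad
\bar F(\phi)(x)=\EX f\big(\phi(x),\eta_\phi(0,x)\big)\,.
\end{equation}
It is nonlocal, and it commutes with translations and rotations. On
constants it reduces to an ordinary differential equation
$\dot w=\bar f(w)$.
\begin{description}
\item[H$_3$] $\bar f$ has exactly three zeros $a<m<b$, and
$\bar f'(a)<0$, $\bar f'(m)>0$, $\bar f'(b)<0$.
\item[H$_4$] Equation~\eqref{e:av} has a solution $\Phi(x_1-ct)$ with
$\Phi$ nonincreasing, $\Phi(-\infty)=b$, $\Phi(+\infty)=a$ and $c>0$.
\end{description}

We hold the slow field at a value~$u_0$ for $t\le0$, let~\eqref{e:v}
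run from $t=-\infty$, and release the slow field at time zero. Thus
$v^\e(0)$ is in equilibrium with~$u_0$.

For a locally finite set $\Pi\subset[0,\infty)\times\R^d$ define
\[
Z_\Pi(t,x)=\begin{cases}
b&\text{if }|x-y|<c(t-s)\text{ for some }(s,y)\in\Pi\,,\\
a&\text{otherwise.}\end{cases}
\]
The \kjma\ field is~$Z_\Pi$ for a Poisson process~$\Pi$ of unit
intensity.

\begin{theorem}\label{thm:main}
Assume \textbf{H$_1$}--\textbf{H$_4$}. There are numbers~$T_\e$ with
\[
0<\liminf_{\e\to0}\e\log T_\e\le\limsup_{\e\to0}\e\log T_\e<\infty
\]
such that, for every bounded continuous~$u_0$ with $\sup u_0<a$, the
field $u^\e(T_\e t,T_\e x)$ converges to the \kjma\ field. The
convergence holds for finite-dimensional distributions on
$(0,\infty)\times\R^d$, and in law in
$L^p_{\rm loc}([0,\infty)\times\R^d)$ for $1\le p<\infty$.
Moreover~\eqref{e:avrami} holds.
\end{theorem}

The scale~$T_\e$ is defined in~\eqref{e:T} through the probability of a
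local event. Our second result computes its exponent for the stochastic
FitzHugh--Nagumo system with a constant bias~$\gamma$, that is, for
\begin{equation}\label{e:fhn}
f(u,v)=u-u^3+v+\gamma\,,\qquad g(u,v)=u-v\,.
\end{equation}
For $h\in L^2((0,\infty)\times\R^d)$ let $w^h$ solve
\begin{equation}\label{e:control}
\p_tw=\D w+w-w^3+\gamma+(1-\D)^{-1}(w+\rho*h)\,,\qquad w(0)=a\,,
\end{equation}
and put
\[
V=\inf\big\{\tfrac12\|h\|^2: w^h(t)\to b
\text{ locally uniformly as }t\to\infty\big\}\,.
\]

\begin{theorem}\label{thm:fhn}
Assume \textbf{H$_2$} and $0<\gamma<4\sqrt6/9$. Then~\eqref{e:fhn}
satisfies all four hypotheses, $0<V<\infty$, and
\[
\lim_{\e\to0}\e\log T_\e=\frac V{d+1}\,.
\]
\end{theorem}

The range of~$\gamma$ is the whole bistable range in which $b$ is
favoured. We do not treat the balanced case $c=0$ or inhibitory
coupling, and we do not compute the subexponential factor in~$T_\e$.

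\section{Some a priori estimates}\label{sec:estimate}

This section shows that the system follows the averaged equation
outside a sparse set of space-time sites. Throughout, $C$ denotes a
large constant and $\nu$ a small one, both independent of~$\e$, and
$\e$ is small.

For a function~$\phi$ of polynomial growth on~$\R^{1+d}$, let $v_\phi$
solve~\eqref{e:v} on the whole time axis with $\phi$ in place
of~$u^\e$. Put $F_\e(\phi)=f(\phi,v_\phi)$. The system becomes one
equation with memory,
\begin{equation}\label{e:closed}
\p_tu=\D u+F_\e(u)\,.
\end{equation}
A \emph{solution from time~$s$} is a function of polynomial growth that
is prescribed for $t\le s$, where it is called the \emph{history}, and
solves~\eqref{e:closed} for $t>s$. Existence and uniqueness
under~\textbf{H$_1$} are standard.

Put $K_\e z(t)=\int_0^\infty e^{-\kappa r}e^{r\D}z(t-\e r)\,dr$. The
derivative of~$F_\e$ is
\begin{equation}\label{e:deriv}
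F_\e'(\phi)z=f_uz+f_vy\,,\qquad\text{where}\quad
\e\p_ty=\D y+g_vy+g_uz\,,
\end{equation}
with coefficients evaluated at $(\phi,v_\phi)$. By the maximum
principle, $0\le y\le C_0K_\e z$ when $z\ge0$. Hence~\eqref{e:closed}
and its linearisation obey the comparison principle. Two solutions from
time~$s$ satisfy
\begin{equation}\label{e:speed}
(u-\tilde u)_+(t,x)\le Ce^{C(t-s)}\sup_{r\le s,\,y}
e^{-\nu|x-y|-\nu(s-r)/\e}(u-\tilde u)_+(r,y)\,.
\end{equation}
To see this, compare with the function of~$(r,y)$ that equals
$e^{\nu\langle y-x\rangle}$ times $e^{C(r-s)}$ for $r\ge s$, and times
$e^{\nu(s-r)/\e}$ for $r\le s$.

For $h\in L^2(\R^{1+d})$ let $W^h=W+\int h\,dt$, and let $D_h$ be the
derivative with respect to this shift. The shift adds
$\sqrt\e\,\rho*h$ to~$g$, so
\begin{equation}\label{e:Dv}
|D_hv_\phi|\le\sqrt\e\,K_\e(\rho*|h|)\,.
\end{equation}
If the history is deterministic, then $D_hu$ solves the linearised
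equation with source $f_vD_hv_\phi|_{\phi=u}$. Therefore $D_hu\ge0$
when $h\ge0$, and by Gronwall's lemma in a weighted supremum norm
\begin{equation}\label{e:Du}
|D_hu(t,x)|\le Ce^{C(t-s)}
\big\|e^{-\nu|x-y|-\nu(s-r)_+/\e}h(r,y)\big\|_{L^2(dr\,dy)}\,.
\end{equation}

Call a functional~$X$ \emph{$\sigma$-Lipschitz} if
$|X(W^h)-X(W)|\le\sigma\|h\|$, and \emph{increasing} if
$X(W^h)\ge X(W)$ for $h\ge0$. We use four standard Gaussian
facts~\cite{Bog}.
\begin{description}
\item[G$_1$] If $X$ is $\sigma$-Lipschitz, then
$\PX\{|X-\EX X|>r\}\le2e^{-r^2/2\sigma^2}$ and
$\EX D_hX\le\|h\|(\EX X^2)^{1/2}$.
\item[G$_2$] If $X,Y$ are Lipschitz and increasing, then the events
$\{X>r\}$ and $\{Y>r'\}$ are positively correlated. This follows from
the Clark--Ocone formula; see also~\cite{Barbato}.
\item[G$_3$] If $\PX\{W^h\in A\}\ge\frac12$, then
$\PX\{W\in A\}\ge\frac14\exp(-\frac12\|h\|^2-2\|h\|)$.
\item[G$_4$] If $\PX\{W\in A\}\ge\frac12$, then with probability at
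least $1-e^{-r^2/2}$ we have $W=\tilde W^h$ for some $\tilde W\in A$
and $\|h\|\le r$. This is Borell's inequality.
\end{description}

Fix $K\ge1$ and let $\Lambda=[-e^{K/\e},e^{K/\e}]^{1+d}$. All points
considered below lie in~$\frac12\Lambda$. Call a function \emph{tame}
with constant~$M$ if it is bounded by
$M(1+\operatorname{dist}(\cdot,\Lambda))$ and has modulus of continuity
$M(|t-t'|^{1/4}+|x-x'|^{1/2})$ on~$\Lambda$. Let $\eta=v_\phi$ for
$\phi\equiv0$. For a \emph{site} $j=(n,k)\in\Z^{1+d}$ put
\[
\xi_j^2=\int_n^{n+1}\sup_{x\in k+[0,1]^d}|\eta(t,x)|^2\,dt\,.
\]

\begin{lemma}\label{lem:bound}
A solution with bounded deterministic history has moments of every
order bounded uniformly in $\e,t,x$. There is $M_0=M_0(K)$ such that
\[
\Omega_0=\{\xi_j\le M_0+\operatorname{dist}(j,\Lambda)\text{ for all }j\}
\]
has probability at least $1-e^{-1/\e}$. On~$\Omega_0$, a solution whose
history is tame with constant~$M_1$ is tame with a constant depending
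only on $M_0$ and~$M_1$.
\end{lemma}

\begin{proof}
By~\eqref{e:Dv}, $\xi_j$ is $C\sqrt\e$-Lipschitz. Let $\eta_*$ be the
spatially smooth Gaussian field obtained when $g=-\kappa v$. Then
$|\eta-\eta_*|\le CK_\e(1+|\eta_*|)$, so $\EX\xi_j\le C$. Now
\textbf{G$_1$} and a union bound give the estimate for~$\Omega_0$.

Since $|v_u|\le|\eta|+C_0K_\e|u|$, for every $\mu>0$ we have
\[
\p_t|u|\le\D|u|-\mu|u|+C_\mu+C_0|\eta|+C_0^2K_\e|u|\,.
\]
For large~$\mu$, the Green function of this inequality is the kernel
of $e^{-\mu t}e^{t\D}$ convolved with a measure that has exponential
moments, uniformly in~$\e$. So $|u(t,x)|$ is bounded by
$C(1+\sum_je^{-\nu|j-(t,x)|}\xi_j)$ plus an exponentially weighted
supremum of the history. This gives the moments and the growth bound.
On the unit cubes of~$\Lambda$ the forcing~$F_\e(u)$ is then bounded in
$L^2_tL^\infty_x$, and Duhamel's formula gives the modulus of
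continuity.
\end{proof}

Enumerate as $(\phi_i,z_i,\psi_i)$, $i\ge1$, all triples from a
countable dense subset of $C_c^\infty(\R^{1+d})$. With a
superscript~$j$ denoting translation by~$j$, put
\[
G_{i,j}=\Big|\int\psi_i^j\big[F_\e(\phi_i^j)-\bar F(\phi_i^j)\big]\Big|
+\Big|\int\psi_i^j\big[F_\e'(\phi_i^j)-\bar F'(\phi_i^j)\big]z_i^j\Big|\,.
\]
The site~$j$, and every point of $j+[0,1)^{1+d}$, is \emph{$q$-good} if
$G_{i,j}\le1/q$ for all $i\le q$. Otherwise it is \emph{bad}. A set is
good if all its points are.

\begin{lemma}\label{lem:bad}
For each~$q$ there is $c_q>0$ such that any $N$ given sites are all bad
with probability at most $2e^{-c_qN/\e}$.
\end{lemma}

\begin{proof}
Let $S$ be the sum of~$G_{i,j}$ over $i\le q$ and the given sites. For
$y$ as in~\eqref{e:deriv} we have $|D_hy|\le CK_\e|D_hv_\phi|$. Both
$K_\e$ and convolution with~$\rho$ are bounded on $L^2(\R^{1+d})$, and
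$\|\sum_j|\psi_i^j|\|_{L^2}\le C\sqrt N$. So $S$ is
$C\sqrt{\e N}$-Lipschitz, by~\eqref{e:Dv}.

For smooth $\phi$ and~$z$, the fields $v_\phi(t)$ and~$y(t)$ differ
by~$O(\e)$ from those obtained by freezing $\phi$ and~$z$ at time~$t$.
Hence the integrals in~$G_{i,j}$ have mean~$O(\e)$. Their variance
is~$O(\e)$ by~\textbf{G$_1$}, so $\EX S\le N/2q$ for small~$\e$. If all
the sites are bad then $S\ge N/q$, and \textbf{G$_1$} gives the bound.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\e_n\to0$ and $q_n\to\infty$. For each~$n$ take a realisation
in~$\Omega_0$ and translate a $q_n$-good point to the origin. Let $u_n$
be solutions from times $s_n\to s\in[-\infty,\infty)$, tame with
constant~$M$. Then a subsequence converges locally uniformly to a
function~$w$ that is bounded by~$M$ and solves~\eqref{e:av} for $t>s$.

Suppose also that $\p_tz_n=\D z_n+F'_{\e_n}(u_n)z_n$ for $t>0$, that
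the histories of~$z_n$ are bounded by $Ce^{\nu|x|+\nu|t|}$, and that
$z_n(0)$ converges locally uniformly. Then $z_n$ converges, locally
uniformly in $t\ge0$, to a solution of $\p_tz=\D z+\bar F'(w)z$. The
same holds with $F'_{\e_n}$ and~$\bar F'$ averaged over the segment
between two such solutions.
\end{lemma}

\begin{proof}
Tameness gives a convergent subsequence. Fix a test function~$\psi$
from the dense set, and choose~$\phi_i$ bounded by $M+1$ and close
to~$w$ on a large compact set. By~\eqref{e:deriv},
$\int\psi F_{\e_n}(u_n)$ is close to $\int\psi F_{\e_n}(\phi_i)$. For
large~$n$, goodness makes this close to $\int\psi\bar F(\phi_i)$, and
so to $\int\psi\bar F(w)$. Thus $F_{\e_n}(u_n)\to\bar F(w)$ weakly,
and $w$ solves~\eqref{e:av}.

By comparison the~$z_n$ grow at most like~$Ce^{\nu|x|}$ on bounded time
intervals, so they are locally equicontinuous for $t\ge0$. Their
histories contribute only~$O(\e_n)$ to the time integral of the
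forcing. The same argument, using the second term of~$G_{i,j}$ and the
bounds on second derivatives, identifies the limit.
\end{proof}

\section{Averaged equation}\label{sec:average}

This section proves two properties of the averaged equation and
transfers them to good regions.

The derivative $\bar F'(\phi)$ is a bounded multiplier plus a positive
kernel dominated by $C(\kappa-\D)^{-1}$. It depends continuously
on~$\phi$ under bounded, locally uniform convergence.
So~\eqref{e:av} has a comparison principle, and its solutions depend
continuously on their data in the same sense. The
propagator~$\cU_w(t,s)$ of the linearisation along~$w$ is strictly
positive, since it dominates $e^{-C(t-s)}e^{(t-s)\D}$. We have
$\bar F'(a)1=\bar f'(a)<0$, and likewise at~$b$. Hence there are
$\mu,\alpha_0>0$ such that
\begin{equation}\label{e:stable}
\bar F'(\phi)1(x)\le-\mu
\end{equation}
whenever $|\phi|\le M$ and $\phi$ is within~$\alpha_0$ of~$a$, or
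of~$b$, on a large enough ball about~$x$. Bounded solutions defined for
all times, which we call \emph{entire}, take values in~$[a,b]$.

Put $\delta=(b-m)/6$.

\begin{lemma}\label{lem:front}
Let $M$, $0<c'<c<c''$, $m'\in(a,m)$ and $\alpha>0$ be given. There are
$T$, $R$ and~$q$ such that the following holds on~$\Omega_0$. Let $u$
be a solution from a time $s\le t$, tame with constant~$M$. Let
$r\ge R$, and let $\{t\}\times B(x,r+R)$ be $q$-good. Then for all
$\tau\in[T,2T]$:
\begin{enumerate}
\item[(i)] $u(t+\tau)\ge a-\alpha$ on $B(x,r)$;
\item[(ii)] if $u(t)\ge b-5\delta$ on $B(x,r)$, then
$|u(t+\tau)-b|\le\alpha$ on $B(x,r+c'\tau)$;
\item[(iii)] if $u(t)\le m'$ on $B(x,r)$, then $|u(t+\tau)-a|\le\alpha$
on $B(x,r-c''\tau)$, and $u<m$ on $[t,t+2T]\times B(x,r-R)$.
\end{enumerate}
The same statements hold for solutions of~\eqref{e:av} bounded by~$M$.
\end{lemma}

\begin{proof}
First let $w$ solve~\eqref{e:av}, with $|w|\le M$. Comparison with
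$\dot w=\bar f(w)$ gives $a-\alpha/2\le w(\tau)\le b+\alpha/2$ for
large~$\tau$. Strict positivity of the propagator gives $\Phi'<0$. As
in~\cite{FM}, for small $\sigma>0$ the functions
\[
\Phi\big(x_1-(c-C\sigma)t\big)-\sigma\qquad\text{and}\qquad
\Phi\big(x_1-(c+C\sigma)t\big)+\sigma
\]
are a subsolution and a supersolution. Indeed, far from the front the
shift by~$\sigma$ has the favourable sign by~\eqref{e:stable}. Near the
front its effect is absorbed by the term~$C\sigma\Phi'$.

Suppose $w(0)\ge b-5\delta>m$ on $\{x_1<0\}$. After a fixed time,
$w\ge a-\sigma/2$ everywhere, and $w\ge b-\sigma$ deep inside this
half-space. So $w$ lies above a translate of the subsolution. If
$\sigma$ is small and $T$ is large, then $|w(\tau)-b|\le\alpha/2$ on
$\{x_1\le c'\tau\}$ for all $\tau\ge T$. In the same way, $w(0)\le m'$
on $\{x_1>0\}$ implies $|w(\tau)-a|\le\alpha/2$ on
$\{x_1\ge c''\tau\}$. Finally, $w(0)\le m'$ on~$\R^d$ implies $w\le m'$
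at all later times.

Now suppose the lemma fails, with this~$T$, along sequences
$R,q\to\infty$ and $\e\to0$. Translate the time~$t$ and the offending
spatial point to the origin. Along a subsequence $B(x,r)$ converges to
a half-space or to~$\R^d$. By Lemma~\ref{lem:compact} the solutions
converge to a solution of~\eqref{e:av}, which contradicts one of the
statements just proved.
\end{proof}

We always take $\alpha<\min(\alpha_0,\delta,m'-a)$, so that (ii)
and~(iii) can be iterated. Say that a function \emph{ignites} at
$(t,x)$ if it exceeds $b-4\delta$ throughout $\{t\}\times B(x,R)$. Let
$\cX$ be the set of entire solutions of~\eqref{e:av} that ignite
nowhere. It is translation invariant, and compact for locally uniform
convergence of $w$ and~$\nabla w$. The next lemma is the key step.
Write $\nabla^r$ for the vector of difference quotients with step~$r$.

\begin{lemma}\label{lem:unstable}
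There is $\delta_1\in(0,m-a)$ with the following property. For
every~$R$ there are positive $T_1$, $r$, $\theta$ and
$\beta\le\theta\delta_1/4$, and a cutoff $\chi\in C_c(\R^d;[0,1])$,
such that
\[
\Psi[w]=|\nabla^rw|+\theta\,(w-m+\delta_1)_+-\beta
\]
satisfies, for all $w\in\cX$,
\begin{equation}\label{e:gain}
\cU_w(T_1,0)\big(\chi\,\Psi[w](0)_+\big)(0)\ge\Psi[w](T_1,0)+\beta/4\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $\pi(w)=(w-m+\delta_1)_+$.

\emph{Step 1: solutions below~$m$.} We choose~$\delta_1$ so that every
entire solution with $w(0)\le m$ satisfies
\begin{equation}\label{e:below}
\cU_w(1,0)\pi(w(0))\ge\pi(w(1))\,,
\end{equation}
with strict inequality everywhere unless $\pi(w(0))\equiv0$. By strict
positivity, only points~$x$ with $w(1,x)\ge m-\delta_1$ need attention.
The function $y=m-w\ge0$ satisfies $y(1)=\mathcal Vy(0)$, where
$\mathcal V$ is the time-one propagator of
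$\D+\int_0^1\bar F'(m-sy)\,ds$. We have $y(1,x)\le\delta_1$. Strict
positivity and equicontinuity then make~$y$ small on
$[0,1]\times B(x,A)$, for any fixed~$A$, as $\delta_1\to0$. So, at the
point~$x$, both $\mathcal V$ and $\cU_w(1,0)$ are within~$o(1)$ of the
propagator along the constant~$m$, as functionals on~$L^\infty$. Hence
\begin{align*}
\cU_w(1,0)(\delta_1-y(0))_+(x)
&\ge\mathcal V(\delta_1-y(0))(x)-o(\delta_1)\\
&=\delta_1e^{\bar f'(m)}-y(1,x)-o(\delta_1)\,.
\end{align*}
Since $\bar f'(m)>0$, this exceeds $\delta_1-y(1,x)$ for
small~$\delta_1$.

\emph{Step 2: decaying solutions.} If $w(0)\le m-\delta_1$ everywhere,
then $w$ tends to~$a$ uniformly. By~\eqref{e:stable} there is an
integer~$T_1$ such that all such $w\in\cX$ lie in the relatively open
set
\[
\mathcal O=\big\{w\in\cX:\ \cU1<\tfrac12\,,\ w(T_1,0)<m-\delta_1\big\}\,.
\]
Here and below $\cU z$ means $\cU_w(T_1,0)z$ evaluated at $x=0$.

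\emph{Step 3: all other solutions.} Define two continuous functions
on~$\cX$ by
\[
\Gamma_1=\cU|\nabla w(0)|-|\nabla w(T_1,0)|\,,\qquad
\Gamma_2=\cU\pi(w(0))-\pi(w(T_1,0))\,.
\]
Choose a unit vector~$e$ with
$e\cdot\nabla w(T_1,0)=|\nabla w(T_1,0)|$. By translation invariance
$e\cdot\nabla w$ solves the linearised equation, so
\[
\Gamma_1=\cU\big(|\nabla w(0)|-e\cdot\nabla w(0)\big)\ge0\,.
\]
If $\Gamma_1=0$, then $w(0)$ is a nondecreasing function of $e\cdot x$.
In that case $w(0)\le m$. Otherwise $w(0)$ would exceed a constant
larger than~$m$ on a half-space, and $w$ would later ignite. If also
$w\notin\mathcal O$, then $\pi(w(0))\not\equiv0$, and
iterating~\eqref{e:below} gives $\Gamma_2>0$.

Thus $\Gamma_1$ has a positive minimum on the compact set
$\{\Gamma_2\le0\}\setminus\mathcal O$. For small $\theta>0$ it follows
that $\Gamma_1+\theta\Gamma_2$ is positive on $\cX\setminus\mathcal O$,
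and so is at least some $\Gamma_0>0$ there. On~$\mathcal O$ both
$\Gamma_1$ and~$\Gamma_2$ are nonnegative.

\emph{Step 4.} Let $\Psi_0=|\nabla w|+\theta\pi(w)-\beta$. Then
\[
\cU\Psi_0(0)-\Psi_0(T_1,0)=\Gamma_1+\theta\Gamma_2+\beta(1-\cU1)\,.
\]
This is at least $\beta/2$ on~$\mathcal O$, and at least
$\Gamma_0-C\beta\ge\beta/2$ elsewhere if $\beta$ is small. The
gradients of functions in~$\cX$ are equicontinuous, so replacing
$\nabla$ by~$\nabla^r$ costs at most~$\beta/8$ for small~$r$. Taking
the positive part of the initial function costs nothing, and inserting
a wide cutoff costs at most~$\beta/8$.
\end{proof}

From now on $m'=m-\delta_1/4$. Note that
\begin{equation}\label{e:Psi}
\Psi[u]\ge\beta\qquad\text{wherever}\qquad u\ge m-\delta_1/2\,.
\end{equation}
Let $\chi$ be supported in $B(0,R_1)$.

\begin{lemma}\label{lem:response}
There are $\lambda>0$ and~$q$, depending on $M$ and~$R$, such that the
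following holds on~$\Omega_0$ for every $n\ge1$. Let
\[
Q=[t-nT_1-q,\,t+q]\times B(x,nR_1+q)
\]
be $q$-good. Let $u$ be a solution, tame with constant~$M$, that starts
before~$Q$ and ignites nowhere in~$Q$. Let $z\ge0$ be a supersolution
of the linearised equation along~$u$, with $z\ge1$ on~$Q$. Then
\[
z(t,x)\ge C^{-1}(1+\lambda)^n\,\Psi[u](t,x)_+\,.
\]
\end{lemma}

\begin{proof}
Since $\Psi[u]$ is bounded on~$Q$, it suffices to prove one step and
iterate. Suppose $z(s)\ge A\Psi[u](s)_+$ on $B(y,R_1)$. Then $z/A$
dominates the solution~$\tilde z$ of the linearised equation with zero
history and value $\chi(\cdot-y)\Psi[u](s)_+$ at time~$s$. We claim
that, for large~$q$ and small~$\e$,
\[
\tilde z(s+T_1,y)\ge\Psi[u](s+T_1,y)+\beta/5\,.
\]
If not, Lemma~\ref{lem:compact} produces a limit $w\in\cX$ that
violates~\eqref{e:gain}. As $\Psi[u]$ is bounded and $z\ge0$, the claim
gives $z\ge A(1+\lambda)\Psi[u]_+$ at $(s+T_1,y)$, for a fixed
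$\lambda>0$.
\end{proof}

\section{Loss of memory}\label{sec:memory}

This section shows that a solution forgets its past unless it forms a
large droplet. Put $L=\lceil1/\e\rceil$ and $\ell=L^6$. Say that $u$
has a \emph{droplet of level~$r$} at $(t,x)$ if $u(t)>r$ throughout
$B(x,L)$.

Fix a constant $a_0<a$. Let $U^n$ be the solution from time~$n\ell$
with history~$a_0$. Given $K$, $\alpha$, $c'$ and~$c''$, we choose~$M$
from Lemma~\ref{lem:bound}, then $T$ and~$R$ from
Lemma~\ref{lem:front}. We then choose~$q$ large enough for Lemmas
\ref{lem:front} and~\ref{lem:response} and for the proof of
Lemma~\ref{lem:forget}. Let $h_\Lambda=\e^{-1/2}1_\Lambda$, and let
$\Omega_\e\subset\Omega_0$ be the event on which
\begin{enumerate}
\item[(a)] every cube of side~$L^8$ in~$\Lambda$ contains fewer than
$N$ bad sites;
\item[(b)] $\int_\Lambda D_{h_\Lambda}U^n\le e^{K'/\e}$ for all~$n$
with $0\le n\ell\le e^{K/\e}$.
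\end{enumerate}
For large constants $N$ and~$K'$ we have $\PX(\Omega_\e)\to1$. For~(a)
this follows from Lemma~\ref{lem:bad} and a union bound. For~(b),
\textbf{G$_1$} and Lemma~\ref{lem:bound} give
$\EX D_{h_\Lambda}U^n(t,x)\le C\|h_\Lambda\|$. The derivative is
nonnegative, so Markov's inequality applies.

\begin{lemma}\label{lem:relax}
On~$\Omega_\e$, let $u=U^n$ and $t-L^2\ge n\ell$. If
$Q=[t-L^2,t]\times B(x,L^3)$ is good and $u$ has no droplet of level
$b-\delta$ in~$Q$, then $|u(t,x)-a|\le\alpha$.
\end{lemma}

\begin{proof}
The solution ignites nowhere in
$Q'=[t-L^2+1,\,t-L^2/4]\times B(x,L^3/2)$. Otherwise
Lemma~\ref{lem:front}(ii) would produce a droplet in~$Q$ within
time~$O(L)$.

The function $z=D_{h_\Lambda}u\ge0$ solves the linearised equation with
a nonnegative source. On~$Q$ that source is at least~$1/C$, because
$f_v\ge\kappa$, $g_v\ge-C_0$ and $\int\rho>0$. Hence $z\ge1/C$ on~$Q'$.
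Lemma~\ref{lem:response}, with a number of steps of order~$L^2$, gives
\[
z\ge e^{L^2/C}\,\Psi[u]_+\qquad\text{on}\quad
[t-L^2/2-1,\,t-L^2/2+1]\times B(x,L^3/3)\,.
\]
Suppose $u(t-L^2/2,y)>m'$ for some $y\in B(x,L^3/4)$. By tameness
and~\eqref{e:Psi}, $\Psi[u]\ge\beta$ on a nearby set of measure at
least~$1/C$. This contradicts~(b), since $L^2\gg1/\e$. So
$u(t-L^2/2)\le m'$ on $B(x,L^3/4)$, and iterating
Lemma~\ref{lem:front}(iii) finishes the proof.
\end{proof}

\begin{lemma}\label{lem:forget}
On~$\Omega_\e$, let $u$ and~$\tilde u$ be two of the~$U^n$, both
started by time $t-L^4$. If neither has a droplet of level $b-\delta$
in $[t-L^4,t]\times B(x,2L^5)$, then
\[
|u-\tilde u|\le\e\qquad\text{on}\quad[t,t+L^3]\times B(x,L)\,.
\]
\end{lemma}

\begin{proof}
Decrease~$\nu$ so that, by~\eqref{e:stable},
$(\D+\bar F'(\phi))e^{\nu\langle\cdot\rangle}
\le-\nu e^{\nu\langle\cdot\rangle}$ whenever
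$\|\phi-a\|_\infty\le\alpha_0$. For integers~$k$ put
\[
A_k=\sup_{s\le k,\,y}e^{-\nu\langle y-x\rangle-\nu(k-s)}
|u-\tilde u|(s,y)\,.
\]
Then $A_k\le C$ by tameness, and $A_{k+1}\le CA_k$ by~\eqref{e:speed}.

Call~$k$ \emph{quiet} if $[k-1,k+1]\times B(x,L^5+q)$ is good and both
solutions are within~$\alpha$ of~$a$ there. By~(a) and
Lemma~\ref{lem:relax}, all but~$O(L^2)$ integers in $[t-L^4,t]$ are
quiet. The difference $u-\tilde u$ solves the linear equation with
operator $\int_0^1F_\e'(\tilde u+s(u-\tilde u))\,ds$. Compare it with
the solution of that equation with history
$A_ke^{\nu\langle y-x\rangle+\nu(k-s)}$. For quiet~$k$,
Lemma~\ref{lem:compact} and the choice of~$\nu$ give
\[
|u-\tilde u|(s,y)\le e^{\nu/2}A_k\,e^{\nu\langle y-x\rangle-\nu(s-k)}
\qquad\text{on}\quad[k,k+1]\times B(x,L^5)\,,
\]
provided $q$ is large. Outside $B(x,L^5)$ we use tameness. Thus for
quiet~$k$
\[
A_{k+1}\le\max\big(e^{-\nu/2}A_k\,,\,Ce^{-\nu L^5/2}\big)\,.
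\]
It follows that $A_{\lfloor t\rfloor}\le e^{-L^4/C}$.
By~\eqref{e:speed}, the difference grows by at most a
factor~$e^{CL^3}$ on the stated set.
\end{proof}

\section{Nucleation and growth}\label{sec:nucleation}

This section defines the nucleation events, shows that they determine
the solution, and proves Theorem~\ref{thm:main}.

For $(n,k)\in\Z^{1+d}$ define a \emph{cell} and its enlargement by
\begin{align*}
Q_{n,k}&=[n\ell,(n+3)\ell]\times\big(L^7k+[0,L^7]^d\big)\,,\\
Q^+_{n,k}&=[(n-1)\ell,(n+3)\ell]\times\big(L^7k+[-L^7,2L^7]^d\big)\,.
\end{align*}
Put
\[
X_{n,k}=\max_{(t,x)\in Q_{n,k}}\ \min_{B(x,L)}U^n(t)\,,\qquad
Y_{n,k}=\EX\big[X_{n,k}\,\big|\,\text{the noise in }Q^+_{n,k}\big]\,.
\]
Thus $X_{n,k}>r$ means that $U^n$ has a droplet of level~$r$ in the
cell. Both functionals are Lipschitz and increasing. By~\eqref{e:Du},
$X_{n,k}$ is $e^{-\ell}$-Lipschitz in the noise outside~$Q^+_{n,k}$. So
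\textbf{G$_1$} gives
\begin{equation}\label{e:XY}
\PX\{|X_{n,k}-Y_{n,k}|>\delta/2\}\le e^{-\ell}\,.
\end{equation}
We add to the definition of~$\Omega_\e$ that
$|X_{n,k}-Y_{n,k}|\le\delta/2$ for all cells in~$\Lambda$.

A cell is \emph{nucleating} if $Y_{n,k}>b-3\delta$. These events have a
common probability~$p_\e$, which does not depend on $K$, $\alpha$, $c'$
or~$c''$. Families of cells whose indices are at distance at least five
are independent.

\begin{lemma}\label{lem:rate}
We have $e^{-C/\e}\le p_\e\le e^{-1/(C\e)}$.
\end{lemma}

\begin{proof}
Take $K=1$, and let $\Omega_1\subset\Omega_0$ be the event that
$Q^+_{0,0}$ is good. By Lemmas \ref{lem:bound} and~\ref{lem:bad}, its
complement has probability at most $e^{-1/(C\e)}$. On~$\Omega_1$,
Lemma~\ref{lem:front}(iii) gives $X_{0,0}<m$. With~\eqref{e:XY} this
proves the upper bound.

On~$\Omega_1$ we have $|U^0|\le M$ in~$\Lambda$. Let $\psi\ge0$ be
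smooth and supported in $[\frac12,2]\times B(0,R+1)$, and let it equal
its maximum $b+M$ on $\{1\}\times B(0,R)$. The $C^2$ norm of~$\psi$ can
be bounded independently of~$R$. So we may take~$R$ from
Lemma~\ref{lem:front} for the tameness constant of the
solution~$\tilde u$ from time~$1$ with history $U^0+\psi$.

Shift the noise by $h=A\e^{-1/2}1_{[0,1]\times B(0,R')}$, with $R'$
large and fixed. This increases~$F_\e$ everywhere, and by at least
$A/C$ on the support of~$\psi$ up to time~$1$. For a large
constant~$A$, the function $U^0+\psi$ is therefore a subsolution of the
shifted equation up to time~$1$. So the shifted solution
dominates~$\tilde u$. On~$\Omega_1$, $\tilde u$ forms a droplet of
level $b-\delta$ in~$Q_{0,0}$, by Lemma~\ref{lem:front}(ii). Since
$\|h\|^2\le C/\e$, the lower bound follows from \textbf{G$_3$}
and~\eqref{e:XY}.
\end{proof}

Group the cells into disjoint \emph{blocks}, with $L$ consecutive
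indices in each direction. The \emph{core} of a block is obtained by
removing the last five layers of cells in each direction. The events
that a core contains a nucleating cell are independent, with a common
probability~$P_\e$. A core contains at least $L^{d+1}/C$ independent
cells, and $L^{d+1}p_\e\to0$. Hence
\[
L^{d+1}p_\e/C\le P_\e\le L^{d+1}p_\e\,.
\]
Each block accounts for space-time volume $L^{d+1}\ell L^{7d}$. Define
the macroscopic scale by
\begin{equation}\label{e:T}
T_\e^{\,d+1}P_\e=L^{d+1}\ell L^{7d}\,.
\end{equation}
Then
\begin{equation}\label{e:logT}
(d+1)\,\e\log T_\e=-\e\log p_\e+o(1)\,.
\end{equation}
Fix~$K$ so large that $T_\e e^{-K/\e}\to0$.

The next two lemmas bound the growth of the invaded region from below
and from above. Fix $0<c_-<c'<c<c''<c_+$.

\begin{lemma}\label{lem:lower}
On~$\Omega_\e$, let $u$ be a tame solution that starts by time~$s$ and
has a droplet of level $b-5\delta$ at $(s,y)$. Let $t-s\ge3\ell$ and
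$|x-y|\le c_-(t-s)$. If all points within distance~$L^2$ of $(t,x)$ are
good, then $|u(t,x)-b|\le\alpha$.
\end{lemma}

\begin{proof}
Call a point \emph{clear} if all points within distance~$L^2$ of it are
good. Fix $c_1\in(c_-,c')$. We first treat a single step, in which
$\ell/2\le t-s\le3\ell$, $|x-y|\le c_1(t-s)$ and $(t,x)$ is clear.

Take the segment from $(s,y)$ to $(t-L^{3/2},x)$, whose speed is less
than~$c'$. Take $N$ spatial translates of it, with a large constant
spacing. The unit cube of a bad site meets the tube of spatial
radius~$2R$ about at most one of them. By~(a), one tube is good. It
starts inside the droplet, so Lemma~\ref{lem:front}(ii) carries a ball
of radius~$R$, on which $u\ge b-5\delta$, to its end. During the
remaining time~$L^{3/2}$ the ball grows inside the good neighbourhood
of $(t,x)$. Therefore $|u(t)-b|\le\alpha$ on $B(x,L)$, and in
particular there is a droplet at $(t,x)$.

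In general, cut the segment from $(s,y)$ to $(t,x)$ into pieces of
duration between $\ell$ and~$2\ell$. By~(a), each intermediate node is
within~$O(L^2)$ of a clear point. Apply the single step along these
clear points.
\end{proof}

\begin{lemma}\label{lem:upper}
On~$\Omega_\e$, suppose that no nucleating cell with $n\ge0$ lies
within distance~$L^8$ of the cone
\[
\mathcal C=\{(s,y):0\le s\le t\,,\ |y-x|\le c_+(t-s)+\ell\}\,.
\]
Then $U^0$ has no droplet of level $b-\delta$ in~$\mathcal C$.
\end{lemma}

\begin{proof}
Write $u=U^0$. In the cells concerned, $U^n$ has no droplet of level
$b-2\delta$. This proves the claim for $s\le3\ell$. We proceed by
induction on $\lfloor s/\ell\rfloor$. Let $(s,y)\in\mathcal C$ with
$s>3\ell$, and put $n=\lfloor s/\ell\rfloor-2$. Let
$\mathcal P(\sigma,r)$ be the statement that $u$ has no droplet of
level $b-\delta$ in $[s-\ell-L^4,\sigma]\times B(y,r)$. By the
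induction hypothesis $\mathcal P(s-\ell,c_+\ell)$ holds.

For $\sigma\in[s-\ell,s-L^3]$, Lemma~\ref{lem:forget} applied to $u$
and~$U^n$ gives
\begin{equation}\label{e:crude}
\mathcal P(\sigma,r)\implies\mathcal P(\sigma+L^3,\,r-2L^5)\,.
\end{equation}
Indeed, a droplet of level $b-\delta$ for~$u$ would be a droplet of
level $b-2\delta$ for~$U^n$.

Cut $[s-\ell,s]$ into intervals of length~$L^3$. Call an interval
\emph{disturbed} if $B(y,L^7)$ contains a bad point during that
interval or during the preceding time~$L^3$. By~(a), at most $4N$
intervals are disturbed, and on these we use~\eqref{e:crude}. Let
$[\sigma,\sigma']$ be a maximal run of undisturbed intervals. If
$\mathcal P(\sigma,r)$ holds, then Lemma~\ref{lem:relax} gives
$u(\sigma)\le m'$ on $B(y,r-L^3)$. Iterating
Lemma~\ref{lem:front}(iii) then yields
\[
\mathcal P\big(\sigma',\,r-c''(\sigma'-\sigma)-2L^3\big)\,.
\]
The total loss of radius over $[s-\ell,s]$ is at most $c''\ell+O(L^5)$.
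A radius of order~$\ell$ remains, so there is no droplet at $(s,y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds on~$T_\e$ follow from Lemma~\ref{lem:rate}
and~\eqref{e:logT}. Suppose first that $u_0\le a_0$. Let $u_-$ be the
solution from time zero with constant history $\inf u_0$, and take~$M$
large enough for it too. Then $u_-\le u^\e\le U^0$.

\emph{The nuclei.} For each block in $t\ge0$ whose core contains a
nucleating cell, take its corner and divide by~$T_\e$. Call the
resulting set~$\Pi_\e$. By independence and~\eqref{e:T}, $\Pi_\e$
converges in law to a Poisson process of unit intensity. Fix a bounded
region in the rescaled variables. It contains $O(1/p_\e)$ cells, of
which a fraction~$O(1/L)$ lie outside the cores. So with probability
tending to one, all its nucleating cells lie in cores.

\emph{Nucleating cells create droplets.} For $n\ge1$ let
$\mathcal D_{n,k}$ be the event that $u_->a_0$ on the part
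of~$Q^+_{n,k}$ with $(n-\frac12)\ell\le t\le n\ell$. Take
$\alpha<a-a_0$. By Lemmas \ref{lem:bad} and~\ref{lem:front}(i),
$\PX(\mathcal D_{n,k})\to1$ uniformly over the region. By
\textbf{G$_2$},
\[
\PX\big(\{Q_{n,k}\text{ is nucleating}\}\setminus\mathcal D_{n,k}\big)
\le p_\e\big(1-\PX(\mathcal D_{n,k})\big)=o(p_\e)\,.
\]
So with probability tending to one, $\mathcal D_{n,k}$ holds for every
nucleating cell of the region with $n\ge1$. On
$\mathcal D_{n,k}\cap\Omega_\e$, estimate~\eqref{e:speed} gives
$u_-\ge U^n-\e$ within spatial distance~$L$ of the cell. Hence $u_-$
has a droplet of level $b-5\delta$ in each of these cells.

\emph{The limit.} Let $(t_\e,x_\e)\to(t,x)$ be deterministic, with
$T_\e t_\e\ge\ell$, and put $y_\e=T_\e(t_\e,x_\e)$. By
Lemma~\ref{lem:bad}, with probability tending to one all points within
distance~$2L^3$ of~$y_\e$ are good. Outside an event of probability
$O(c_+-c_-)+o(1)$, one of two cases occurs.

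In the first case, $\Pi_\e$ has a point well inside the backward cone
of speed~$c_-$ from $(t,x)$. Then $u_-(y_\e)\ge b-\alpha$ by
Lemma~\ref{lem:lower}. That lemma applies to $U^0\ge u_-$ as well, so
$U^0(y_\e)\le b+\alpha$.

In the second case, $\Pi_\e$ has no point near the backward cone of
speed~$c_+$. Then $U^0(y_\e)\le a+\alpha$ by Lemmas \ref{lem:upper}
and~\ref{lem:relax}, while $u_-(y_\e)\ge a-\alpha$ by
Lemma~\ref{lem:front}(i).

Neither $T_\e$ nor~$\Pi_\e$ depends on $\alpha$, $c_-$ or~$c_+$.
Letting $\alpha\to0$ and $c_\pm\to c$, we obtain
\begin{equation}\label{e:prob}
u^\e(y_\e)-Z_{\Pi_\e}(t,x)\to0\qquad\text{in probability.}
\end{equation}
This gives the finite-dimensional convergence. With the moment bounds
of Lemma~\ref{lem:bound}, it also gives convergence in law
in~$L^p_{\rm loc}$ and convergence of the mean. The backward cone has
volume $\omega_dc^dt^{d+1}/(d+1)$, which proves~\eqref{e:avrami}.

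Finally, let $T_\e$ and~$T'_\e$ be built from two constants $a_0$
and~$a_0'$. Both scales serve for initial data below both constants.
The right side of~\eqref{e:avrami} is strictly increasing in~$t$, so
\eqref{e:prob} forces $T_\e/T'_\e\to1$. By~\eqref{e:prob} again, one
scale serves for every~$u_0$ with $\sup u_0<a$.
\end{proof}

\section{Application to the stochastic FitzHugh--Nagumo system}
\label{sec:fhn}

For~\eqref{e:fhn}, \textbf{H$_1$} holds with $\kappa=1$, and
$v_u=\eta+K_\e u$ with $\eta$ centred and Gaussian. Thus
\[
\bar F(w)=w-w^3+\gamma+(1-\D)^{-1}w\,,\qquad
\bar f(w)=2w-w^3+\gamma\,.
\]
For $0<\gamma<4\sqrt6/9$ this gives \textbf{H$_3$}, with $m<0$ and
$\int_a^b\bar f=-m(b-a)^3/4>0$.

On functions of~$x_1$ alone, $(1-\D)^{-1}$ is convolution with
$J(x)=e^{-|x|}/2$. Chen~\cite{Chen} proves that
$\p_tw=\p_x^2w+J*w-w+\bar f(w)$ has a monotone front joining $b$
to~$a$, which attracts step-like data, whenever $\bar f$ is bistable
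and $J$ is a $C^1$ probability density with integrable derivative. For
even~$J$, multiplying the equation by~$\Phi'$ shows that every monotone
front satisfies
\[
c\int(\Phi')^2=\int_{\Phi(+\infty)}^{\Phi(-\infty)}\bar f\,.
\]
Approximate our kernel by even $C^1$ densities bounded by $Ce^{-|x|}$,
and normalise the fronts by $\Phi(0)=(a+m)/2$. Their speeds are
positive by the identity, and bounded by the analogue
of~\eqref{e:speed}. A subsequence converges to a front with $c\ge0$,
$\Phi(+\infty)=a$ and $\Phi(-\infty)\in\{m,b\}$. The identity excludes
the value~$m$ and gives $c>0$. This proves~\textbf{H$_4$}.

A sufficiently large control on a bounded set makes~$w^h$ ignite, so
$V<\infty$ by Lemma~\ref{lem:front}. The next lemma shows that~$V$ is
insensitive to a small increase of the bias everywhere. In it, $R$ is
given by Lemma~\ref{lem:front} for a bound~$M$ on all solutions
of~\eqref{e:control} with $\frac12\|h\|^2\le V$ and bias at most
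$\gamma+1$.

\begin{lemma}\label{lem:robust}
For every $V'<V$ there is $\sigma>0$ with the following property. If
$h\ge0$ and $\frac12\|h\|^2\le V'$, then the solution
of~\eqref{e:control} with bias $\gamma+\sigma$ and the same initial
value~$a$ ignites nowhere.
\end{lemma}

\begin{proof}
Suppose that $\sigma_n\to0$ and that solutions~$w_n$ with
controls~$h_n$ ignite. We have $w_n\ge a$. By Lemma~\ref{lem:front},
$S_n(t)=\sup_xw_n(t,x)$ exceeds~$m$ for all large~$t$.

Let $t_n$ be times with $S_n(t_n)\to a$, for instance $t_n=0$. Let
$t_n'$ be the first later time at which $S_n=a+\alpha$.
By~\eqref{e:stable}, for $t_n\le t\le t_n'$,
\begin{equation}\label{e:small}
S_n(t)-a\le e^{-\mu(t-t_n)}\big(S_n(t_n)-a\big)+C\sigma_n
+C\int_{t_n}^te^{-\mu(t-s)}\|h_n(s)\|\,ds\,.
\end{equation}
So the interval $[t_n,t_n']$ uses a fixed positive amount
of~$\|h_n\|^2$. We show that, along a subsequence, there are
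$t_n''>t_n'$ with $S_n(t_n'')\to a$. Repeating the argument then
exhausts the control in finitely many rounds, a contradiction.

Shift time so that $t_n'=0$. Pass to a subsequence along which the
measures $\|h_n(t)\|^2dt$ converge vaguely. The limit is finite, so for
large~$n$ the control is small on any late time window of fixed length.
It suffices to prove that
\begin{equation}\label{e:late}
\limsup_{n\to\infty}S_n(t)\le m'\qquad\text{for all large }t\,.
\end{equation}
Indeed, comparison with $\dot w=\bar f(w)$ then gives
$\limsup_nS_n(t)\to a$ as $t\to\infty$, and we let $t_n''\to\infty$
slowly.

Suppose~\eqref{e:late} fails. Fix a large integer~$k$, and then a
large~$t$ with $w_n(t,x_n)>m'$ along a subsequence. Let $Q$ be the box
of Lemma~\ref{lem:response} with $k$ steps and apex $(t,x_n)$. Add
to~$h_n$ the constant~$A$ on a fixed neighbourhood of~$Q$, and call the
resulting solution~$w_n^A$. Its derivative in~$A$ is at least~$1/C$
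on~$Q$. Lemma~\ref{lem:response} holds, with the same proof, for the
averaged equation with a small forcing, smallness taking the place of
goodness. So if $A$ is small and $w_n^A$ does not ignite in~$Q$,
then~\eqref{e:Psi} gives
\[
\p_Aw_n^A(t,x_n)\ge(1+\lambda)^k/C\,.
\]
Since the solutions are bounded, some $A\le C(1+\lambda)^{-k}$ causes
ignition in~$Q$. The volume of~$Q$ is polynomial in~$k$. So for
large~$k$ the modified control has cost at most $V''=(V+V')/2$.

Centre at~$x_n$ and let $n\to\infty$. We obtain a solution with
bias~$\gamma$ and cost at most~$V''$ that is at least $b-4\delta$ on a
ball of radius~$R$ at some time. Either it equals~$a$ at an earlier
finite time, or it stays below $a+\alpha$ for all $t\le0$. In the
second case \eqref{e:stable} shows that it is the limit of solutions
started from~$a$ at earlier and earlier times, with the same control.
In both cases some solution started from~$a$, with cost at most~$V''$,
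exceeds $b-5\delta$ on a ball of radius~$R$. It converges to~$b$ by
Lemma~\ref{lem:front}, which contradicts $V''<V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fhn}]
By~\eqref{e:logT} we must show that $\e\log p_\e\to-V$. Positivity
of~$V$ then follows from Lemma~\ref{lem:rate}.

\emph{Lower bound.} Let $w^h\to b$. Replacing $h$ by~$|h|$, we may
assume $h\ge0$. At some time $w^h$ exceeds $b-\delta$ on a prescribed
large ball. This remains true if we truncate~$h$ to have compact
support, start from~$a_0$, and delay~$h$ for long enough. Shifting the
noise by $h/\sqrt\e$ adds $K_\e(\rho*h)$ to~$F_\e$. By Lemmas
\ref{lem:bound}--\ref{lem:compact}, the shifted solution converges in
probability, locally uniformly, to the controlled one. Once the ball
has formed, the shifted solution dominates the solution with the same
history and the unshifted noise. By Lemma~\ref{lem:front}, the latter
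forms a droplet of level $b-\delta$ in~$Q_{0,0}$ with probability
tending to one. Now \textbf{G$_3$} and~\eqref{e:XY} give
$\liminf\e\log p_\e\ge-V$.

\emph{Upper bound.} Let $0\le V'<V$, and take $\sigma$ from
Lemma~\ref{lem:robust}. Write $Q^+=Q^+_{0,0}$. Let $u$ be defined
like~$U^0$, but with $\eta1_{Q^+}$ in place of~$\eta$. By the
comparison used for~\eqref{e:speed} and Markov's inequality,
$|u-U^0|\le\e$ within spatial distance~$L$ of~$Q_{0,0}$, outside an
event of probability~$e^{-\ell}$. Let $\zeta$ solve
\[
\p_t\zeta=\D\zeta-\zeta+\eta1_{Q^+}\,,\qquad\zeta=0\text{ for }t\le0\,.
\]
It is Gaussian with variance~$O(\e)$, and it is equicontinuous
on~$\Omega_0$. A union bound over a fixed grid shows that
$\{\sup|\zeta|\le\sigma'\}$ has probability at least~$\frac12$, for any
fixed $\sigma'>0$ and small~$\e$.

By~\textbf{G$_4$}, outside an event of probability~$e^{-V'/\e}$ the
noise is a shift of a noise~$\tilde W$ in this event by $h/\sqrt\e$,
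with $\frac12\|h\|^2\le V'$. The shift adds $K_\e(\rho*h)$ to~$\eta$.
We have
\[
K_\e(\rho*h)=(1-\D)^{-1}\rho*\tilde h\,,\qquad\|\tilde h\|\le\|h\|\,,
\]
because the Fourier multiplier of $(1-\D)K_\e$ has modulus at most one.
The function $y=u-\zeta(\tilde W)$ is bounded and H\"older continuous,
uniformly in~$\e$. Hence $K_\e y-(1-\D)^{-1}y\to0$ uniformly, and
\[
\p_ty\le\D y+y-y^3+\gamma+C\sigma'+o(1)
+(1-\D)^{-1}\big(y+\rho*|\tilde h|\big)\,.
\]
Choose~$\sigma'$ so small that $C\sigma'<\sigma$ and
$\sigma'<\delta/4$. By comparison and Lemma~\ref{lem:robust}, $y$
ignites nowhere. Therefore $X_{0,0}<b-7\delta/2$. With~\eqref{e:XY}
this gives $p_\e\le e^{-V'/\e}+2e^{-\ell}$, and we let $V'\to V$.
\end{proof}

\end{document}
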